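\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Anosov diffeomorphisms of $4$--manifolds]{Anosov diffeomorphisms of $4$--manifolds and symplectic structures with $K=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the virtual Betti numbers of symplectic $4$--manifolds with trivial canonical class to prove the Anosov--Smale conjecture in dimension four. Transitivity is not assumed: it is part of the conclusion.
\end{abstract}

\maketitle

\section{Introduction and main results}

Two questions on Anosov diffeomorphisms have been open since the work of Smale and Franks \cite{Sm67,Fr70}: whether every such diffeomorphism is transitive, and whether it is topologically conjugate to an affine automorphism of an infranilmanifold. In this paper we answer both in dimension $4$.

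We first fix some terminology. A diffeomorphism $f$ of a closed manifold $M$ is \emph{Anosov} if there is an invariant splitting $TM=E^u\oplus E^s$ with $E^u$ uniformly expanded and $E^s$ uniformly contracted. It is \emph{transitive} if it has a dense orbit. We call an oriented subbundle of $TM$ of rank $k$ \emph{taut} if some smooth closed $k$--form is positive on it. All manifolds are connected.

The conjugacy is known to exist, among others, in the following cases:
\begin{enumerate}
\item $E^u$ or $E^s$ has rank one \cite{Fr70,Ne70};
\item $M$ is an infranilmanifold \cite{Ma74};
\item the rates of expansion and contraction are suitably pinched \cite{BM81};
\item $f$ is holomorphic and $E^u$ or $E^s$ has complex rank one \cite{Gh95,Zh26}.
\end{enumerate}
The first case covers dimensions $2$ and $3$. In dimension $4$ it leaves the diffeomorphisms for which both bundles have rank two. Our result is the following.

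\begin{mainthm}\label{main}
Every $C^1$ Anosov diffeomorphism of a closed smooth $4$--manifold is topologically conjugate to a hyperbolic affine automorphism of a flat manifold. In particular, it is transitive.
\end{mainthm}

\begin{remark}
\begin{enumerate}
\item The closest earlier results exclude Anosov diffeomorphisms, sometimes only transitive ones, on particular families of manifolds. See Gogolev--Rodriguez Hertz \cite{GRH14}, Gogolev--Lafont \cite{GL16} and, for $4$--manifolds with a Thurston geometry, Neofytidis \cite{Ne21}. Theorem \ref{main} has no hypothesis on the manifold.
\item Our strategy comes from Friedl and Vidussi \cite{FV11}. They identify a $4$--manifold with a free circle action and $K=0$ by applying the Seiberg--Witten constraints to all its finite covers. They then confront the resulting bounds on virtual Betti numbers with the Lubotzky alternative. Here a diffeomorphism replaces the circle action, and the Lefschetz formula replaces the Lubotzky alternative. The use of abelian covers to obstruct Anosov diffeomorphisms goes back to Hirsch \cite{Hi71}.
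\end{enumerate}
\end{remark}

To produce a symplectic form we need both bundles to be taut. For a transitive diffeomorphism this follows from the existence of the Ruelle--Sullivan currents \cite{RS75}. Without transitivity, an attractor might carry a null-homologous cycle of unstable leaves, and most of the paper is spent excluding such cycles. The new ingredients are a rescaling lemma for holonomy and a self-similar primitive of the cycle, which we play against the topology of the stable planes.

\section{Proofs and discussion}

We divide the proof of Theorem \ref{main} into two statements. Theorem \ref{symp} gives the classification when both bundles are taut, and Theorem \ref{taut} shows that they always are. We use freely the spectral decomposition and the shadowing theory of Anosov diffeomorphisms \cite{Bo75}.

In both statements $f$ is smooth and $E^u,E^s$ are oriented. Replacing $f$ by a power, we assume that it preserves these orientations, that it has a fixed point, and that its basic sets are mixing. We use a metric for which $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$ are at most $\nu<1$.

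\begin{theorem}\label{symp}
Suppose that $E^u$ and $E^s$ are taut and of rank two. Then a lift of a power of $f$ to a finite cover of $M$ is topologically conjugate to a hyperbolic automorphism of $T^4$.
\end{theorem}

\begin{proof}
Let $\alpha,\beta$ be closed $2$--forms that are positive on $E^u$ and $E^s$ respectively. The restriction of $(f^n)^*\alpha$ to $E^u$ grows exponentially. The component of its class belonging to eigenvalues of $f^*$ of modulus at most $1$ grows at most polynomially. Subtracting the harmonic representative of that component for large $n$, we can assume that $(f^{-k})^*[\alpha]\to0$ as $k\to\infty$. Likewise we can assume that $(f^k)^*[\beta]\to 0$.

In analogy with Mitsumatsu's construction for Anosov flows \cite{Mi95}, put
\[ \omega_\pm=(f^n)^*\alpha\pm(f^{-n})^*\beta . \]
Let $J_u,J_s\geq\nu^{-2n}$ be the Jacobians of $Df^n|_{E^u}$ and $Df^{-n}|_{E^s}$. Since $E^u$ has rank two, $\|Df^n|_{E^u}\|\leq\nu^nJ_u$. So the component of $(f^n)^*\alpha$ on $\Lambda^2E^u$ is comparable to $J_u$, and its other components are $o(J_u)$. The symmetric statement holds for $(f^{-n})^*\beta$. The product of the two forms is thus comparable to $J_uJ_s$, while their squares $(f^n)^*(\alpha^2)$ and $(f^{-n})^*(\beta^2)$ are $o(J_u)$ and $o(J_s)$. For large $n$ the forms $\omega_\pm$ are therefore symplectic, and they induce opposite orientations.

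Both forms are positive on $E^u$. Hence their canonical classes are $K_\pm=-e(E^u)\mp e(E^s)$. These are invariant under $f$, so they pair trivially with $[\alpha]$ and $[\beta]$, and $K_\pm\cdot[\omega_\pm]=0$. We now use two facts on closed symplectic $4$--manifolds.
\begin{enumerate}
\item If $b_2^+>1$ and $K\cdot[\omega]=0$, then $K=0$ \cite{Ta95}.
\item If $K=0$, then either $(b_2^+,b_2^-)=(3,19)$, or the Euler characteristic and signature vanish and $b_1\leq4$ \cite{Ba08,Li06}. If $b_1=4$, the rational cohomology ring is that of $T^4$ (\cite{RS00}; see \cite[Section 4.2.1]{Li15}).
\end{enumerate}
As $[\omega_+]\neq0$, the isometry $f^*$ of $H^2(M;\Z)/\mathrm{torsion}$ has infinite order. Unimodular lattices of rank at most two have finite isometry groups, so $b_2\geq3$. Thus $b_2^+>1$ for one orientation, and there $K=0$. The values $(3,19)$ are impossible, since (1) and (2) would then apply to the opposite orientation. Hence $b_1\in\{3,4\}$.

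The condition $K=0$ passes to finite covers. So all finite covers have $b_1\leq4$ and Euler characteristic zero. We replace $M$ by one with maximal $b_1$, and $f$ by a lift of a power that has a fixed point. Now \emph{every finite cover of $M$ is a rational homology equivalence.}

Let $H=H_1(M;\Z)/\mathrm{torsion}$, let $A=f_*\in\mathrm{Aut}(H)$, and lift $f$ to a map $\tilde f$ of the $H$--cover having a fixed point. A fixed point $x$ of $f^n$ has a class $\tilde f^n(\tilde x)-\tilde x\in H/(A^n-1)H$. All fixed points have index $+1$. Let $G$ be a finite quotient of $H/(A^n-1)H$. Each lift of $f^n$ to the $G$--cover has Lefschetz number $L(f^n)>0$, and its fixed points are the preimages of the fixed points of $f^n$ with a given class in $G$. So each class in $G$ contains $L(f^n)/|G|$ fixed points. It follows that no eigenvalue of $A$ is a root of unity, and that each class in $H/(A^n-1)H$ contains exactly
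\begin{equation}\label{count}
L(f^n)/|\det(A^n-1)|
\end{equation}
fixed points.

Suppose that $b_1=3$. After taking a power, $A$ has eigenvalues $a_1,a_2,a_3$ with product $1$. Its characteristic polynomial is irreducible, so the multiplicative relations among the $a_i$ form a subgroup of $\Z^3/\Z(1,1,1)$ invariant under a $3$--cycle. This subgroup does not have finite index, so it is zero. If $c_1,\dots,c_4$ are the eigenvalues on $H_2$, then
\[ L(f^n)=2-\sum_i(a_i^n+a_i^{-n})+\sum_kc_k^n . \]
The Hadamard quotient theorem \cite{vdP88} says that a quotient of integer linear recurrences which is an integer for all $n\geq1$ is a linear recurrence. We apply it to $L(f^n)/\det(A^n-1)$. After taking another power, all roots involved generate a torsion-free group $\Gamma$, and then $a_1-1$ divides $2-\sum(a_i+a_i^{-1})+\sum c_k$ in the group ring $\C[\Gamma]$. In $\C[\Gamma/\langle a_1\rangle]$ this reads $\sum c_k=2a_2+2a_2^{-1}$. So $c_1=a_1^pa_2^qa_3^r$ with $q-r=\pm1$. By symmetry $r-p$ and $p-q$ also lie in $\{\pm1\}$. This is absurd, as the three numbers add up to zero.

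So $b_1=4$, and (2) shows that the number (\ref{count}) is $1$. The matrix $A$ is hyperbolic. Otherwise its eigenvalues would be $r^{\pm1},e^{\pm i\phi}$ with $|r|>1$ and $\phi/\pi$ irrational, and $L(f^n)\sim|r|^n|1-e^{in\phi}|^2$. But the number of fixed points of $f^n$ is comparable to $e^{nh_{\mathrm{top}}(f)}$.

By Franks' theorem \cite{Fr70} there is a continuous map $h\colon M\to T^4=(H\otimes\R)/H$ inducing the identity on $H$, whose lift satisfies $\tilde h\tilde f=A\tilde h$. It sends a fixed point of $f^n$ of class $v$ to $(A^n-1)^{-1}v$. So $h$ is a bijection on periodic points. Since $A$ is transitive with dense periodic points, some basic set $\Lambda_0$ maps onto $T^4$. The preimage in $\Lambda_0$ of a periodic orbit contains a periodic point, by the closing lemma and the expansivity of $A$. Therefore $\Lambda_0$ contains all periodic points of $f$, and $f$ is transitive.

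Finally, let $Y=\{(x,y)\,|\,h(x)=h(y)\}$. By shadowing and the expansivity of $A$, each chain recurrent point of $f\times f$ on $Y$ is a limit of periodic points of $Y$. So it lies on the diagonal. Thus every orbit in $Y$ tends to the diagonal in both time directions. The diagonal is chain transitive, so every point of $Y$ is chain recurrent. Hence $h$ is injective.
\end{proof}

We turn to tautness. Here the dimension of $M$ plays no role.

\begin{theorem}\label{taut}
If $E^s$ has rank two, then $E^u$ is taut.
\end{theorem}

If $f$ is transitive, the stable Ruelle--Sullivan current \cite{RS75} is closed and has full support. Smoothing it by an average over diffeomorphisms $C^1$--close to the identity gives the required form. From now on we assume that $f$ is not transitive and that $E^u$ is not taut. We will show that some attractor meets the stable planes in lines, and then that this too is impossible.

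\subsection*{Rescaling holonomy}
Put $D=10+\max\|Df^{-1}\|$. Scale the metric so that stable balls of radius $100D$ are convex, almost Euclidean, and lie in local product boxes. Let $d$ be the intrinsic distance in the stable leaves, which are planes. Put $d_n(x,y)=d(f^{-n}x,f^{-n}y)$, so that $\nu^{-1}d_n\leq d_{n+1}\leq Dd_n$, and write $B_n(x,r)$ for the open $d_n$--ball. Continua, arcs and balls lie in stable leaves unless we say otherwise. The letters $c,C$ denote positive constants.

\emph{Holonomy} means holonomy between stable leaves along unstable leaves. If $x_i\to x$, then larger and larger balls about $x_i$ are carried into the leaf of $x$ by holonomies whose displacement tends to $0$. We call this \emph{transport}. It changes $d_n$--distances of size at most $100$ by $o(1)$, uniformly in $n\geq0$.

A \emph{slide} of a continuum is a finite composition of small holonomies, each defined on a ball containing the current continuum. Fix $\delta_0$ such that holonomies of displacement at most $\delta_0$ change distances up to $10D$ by at most $1$. A \emph{move} of a continuum of diameter at most $D$ is such a holonomy, defined on the ball of radius $2D$ about one of its points. There is $\delta_1>0$ such that any of its points can be sent by a move to any point within unstable distance $\delta_1$. The continuum is \emph{$R$--rigid} if no sequence of at most $R$ moves makes its diameter exceed $D$. It is \emph{rigid} if this holds for all $R$. A rigid continuum can be slid along every unstable path, and all its slides have diameter at most $D$.

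Every nondegenerate continuum has an iterate $A_0$ with $1\leq\diam A_0\leq D$. We define its \emph{descendants} $A_i$ inductively, stopping if $A_i$ is rigid. Otherwise we apply to $A_i$ a shortest sequence of moves making the diameter exceed $D$, and then the least positive power of $f$ bringing it back to at most $D$. The result is $A_{i+1}$, and $\diam A_{i+1}\geq1$. The next lemma is modelled on Brody's reparametrization argument \cite{Br78}.

\begin{lemma}\label{rescale}
\begin{enumerate}
\item For each $R$ there is a number $i(R)$, independent of $A_0$, such that some $A_i$ with $i\leq i(R)$ is $R$--rigid.
\item Suppose that $R$--rigid continua with $R\to\infty$ converge to a continuum $A$ that meets an attractor $\Lambda$. Then $A\subset\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that none of $A_0,\dots,A_i$ is $R$--rigid. Let $n_j$ be the total power of $f$ used to reach $A_j$, so that $j\leq n_j\leq Cj$. Put $Y_j=f^{-n_j}A_j$. The conjugated moves taking $Y_j$ to $Y_{j+1}$ displace each point by at most $R\delta_0\nu^{j}$. Choose $j_0$ with $R\sum_{j\geq j_0}\nu^j\leq1$. For $i\geq j_0$ the resulting map $Y_{j_0}\to Y_i$ displaces each point by at most $\delta_0$.

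Two points of $Y_{j_0}$ at distance at most $1$ stay within distance $2$ throughout. Indeed, as long as they do, the geodesic joining them lies in the domain of the next conjugated move. So their images are related to the original pair by a holonomy of displacement at most $\delta_0$. Now any two points of $Y_{j_0}$ are joined within $Y_{j_0}$ by a chain of steps of size at most $1$, whose number is bounded in terms of $j_0$. This bounds $\diam Y_i$ in terms of $R$. As $\diam Y_i\geq\nu^{-i}$, we obtain (1).

For (2), note that $A$ can be slid along any unstable path, since this takes a bounded number of moves, during which the approximating continua keep diameter at most $D$. So for $y\in A$, every point of the unstable leaf of $y$ lies on a stable leaf that meets $\Lambda$. That unstable leaf contains a point of some basic set, which must then be $\Lambda$. Hence $y\in\Lambda$.
\end{proof}

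\subsection*{An exact cycle and its primitive}
We begin as in Sullivan's work \cite{Su76}. Let $\xi$ be the unit multivector orienting $E^u$. Since $E^u$ is not taut, the Hahn--Banach theorem gives a probability measure $m$ such that the current $T=\xi m$ vanishes on all closed forms. Thus $T$ is exact. These measures form a compact convex set on which $f$ acts projectively. By the Schauder--Tychonoff theorem we can assume that $f_*T=\lambda T$. Necessarily $\lambda>1$.

The current $T$ is given by a holonomy invariant transverse measure $\mu$. As the foliation is not smooth, we include the argument. Let $g$ be a continuous function on a foliation box, constant on unstable plaques. Take a partition of unity $\chi_i$ subordinate to small product boxes $U_i$. On each component of the intersection of $f^n(U_i)$ with the given box, the oscillation of $g$ tends to $0$ uniformly as $n\to\infty$. Multiply $\chi_i\circ f^{-n}$ on that component by a value taken there by $g$, and add up. We get smooth functions $g_n\to g$ with $dg_n|_{E^u}\to0$. Hence $gT$ is closed in the box. Disintegrating $m$ along plaques, we find that almost every conditional current is closed, so is a multiple of its plaque. This gives $\mu$.

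On stable leaves $\mu(f^{-1}E)=\lambda\mu(E)$. The support of $T$ is closed, invariant and a union of unstable leaves, so it contains an attractor $\Lambda\neq M$. Every unstable leaf of $\Lambda$ is dense in $\Lambda$. We write $X$ for the intersection of $\Lambda$ with the stable leaf under discussion. By compactness, for all $n$ and $r>0$,
\begin{equation}\label{reg}
\mu(B_n(x,r))\leq C_r\lambda^{-n},\qquad\text{and}\qquad \mu(B_n(x,r))\geq c_r\lambda^{-n}\ \text{ if }x\in X .
\end{equation}
In particular $\mu$ has no atoms. Let $\kappa=e^{h_{\mathrm{top}}(f|_\Lambda)}>1$, and fix $\tau$ with $1<\tau<\min(\lambda,\kappa)$.

In a small chart write the plaques as graphs $w=g_z(u)$ with $w\in\C$, and put $F_z=w-g_z(u)$. The integrable $1$--form
\[ \sigma=\frac1{2\pi}\int d\arg F_z\;d\mu(z) \]
satisfies $d\sigma=T$, with the appropriate sign convention. Let $F_z'$ be another $C^1$--continuous family of submersions defining the plaques, with the same coorientation. Near a given point, $F'_z$ is obtained from $F_z$ by applying a real $2\times2$ matrix function close to a fixed matrix of positive determinant. Therefore
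\begin{equation}\label{angle}
\arg(F_z'/F_z)\text{ has locally, off the plaque, a continuous branch bounded uniformly in }z .
\end{equation}
Plaques that stay away from the point contribute smooth closed forms. By dominated convergence, $\sigma'-\sigma$ is locally the differential of a continuous function.

A \emph{potential} is a current $\theta$ on $M$ that is locally of the form $b\sigma+dG$, with $G$ continuous and $b=b(\theta)\in\R$. There is one with $b=1$. Indeed, a primitive of $T$ is locally $\sigma_i+du_i$, where the $u_i$ are distributions with continuous differences, and we subtract from it $d\sum\chi_iu_i$ for a partition of unity $\chi_i$.

The operator $\Phi=\lambda^{-1}(f^{-1})^*$ acts on potentials and preserves $b$. The subspace $dC^0(M)$ has codimension $b_1(M)+1$, and $\Phi-1$ is invertible on it because $\lambda>1$. So the generalized eigenspace $V$ of $\Phi$ for the eigenvalue $1$ is finite dimensional, and contains some $\theta_0$ with $b(\theta_0)=1$. We choose a norm on $V$ with $\|\Phi^{\pm1}\|\leq\tau$ and $\|\theta_0\|=1$.

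A path is \emph{admissible} if each small subpath misses almost every plaque and the change of $\arg F_z$ along it is $\mu$--integrable. For such a path $p$ the local formula defines a number $\theta(p)$, which is independent of the charts by (\ref{angle}). For all $n$,
\begin{equation}\label{scale}
\theta(p)=\lambda^{-n}(\Phi^{-n}\theta)(f^{-n}p).
\end{equation}
Let $\osc(p)$ be the supremum of $|\theta(q)|$ over subpaths $q$ of $p$ and $\theta\in V$ of norm one. Put $\osc_n(p)=\osc(f^{-n}p)$. Then
\begin{equation}\label{growth}
(\lambda/\tau)\osc_n\leq\osc_{n+1}\leq\lambda\tau\osc_n .
\end{equation}
An \emph{$n$--short arc} is a $\mu$--null arc made of at most two $d_n$--geodesic segments, of total $d_n$--length at most $50$. Only countably many geodesics from a point have positive measure. So any geodesic segment of length less than $50$ is approximated by short arcs with the same endpoints.

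\begin{lemma}\label{pot}
\begin{enumerate}
\item If a Jordan domain $\Delta$ in a stable leaf has admissible boundary, then $\mu(\Delta)=|\theta_0(\partial\Delta)|$.
\item Every $n$--short arc is admissible and has $\osc_n\leq C$.
\item Holonomy preserves admissibility, and it preserves $\theta(p)$ for $\theta\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a stable leaf with a smooth coordinate $w$ we can replace $F_z$ by $w-z$, as in (\ref{angle}). So $\theta_0$ of a loop is the integral of its winding number, which gives (1). The change of $\arg(w-z)$ along a straight segment is at most $\pi$, which with compactness gives (2).

Let $u$ be a small path in an unstable plaque. Consider another plaque $z$, and let $n$ be the number of backward iterates for which the two plaques stay close. By (\ref{angle}), each application of $f^{-1}$ alters the change of $\arg F_z$ along $u$ by a bounded amount, and after $n$ steps this change is bounded. So it was at most $C(n+1)$, which is integrable by (\ref{reg}). Thus $u$ is admissible and $|\theta(u)|\leq C\|\theta\|$. Applying this to $f^{-k}u$ and using (\ref{scale}), we get $\theta(u)=0$. A stable path and its holonomy image are homotopic through plaques, and this homotopy avoids every plaque that the path avoids. The tracks of the endpoints are unstable paths, so (3) follows.
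\end{proof}

\subsection*{Finiteness of long continua}
Our next goal is the following property.
\begin{itemize}
\item[(F)] For no $\delta>0$ does a bounded part of a slice $X$ contain infinitely many disjoint continua of diameter at least $\delta$.
\end{itemize}
Since unstable leaves are dense in $\Lambda$, either $\mu(X)=0$ in all leaves or every nonempty open subset of every slice has positive measure.

\begin{lemma}\label{thin}
Suppose that $\mu(X)=0$ or that \textup{(F)} fails. Then any two distinct points of a continuum $A\subset X$ are joined, in any neighborhood of $A$, by admissible arcs with arbitrarily small $\osc$.
\end{lemma}

\begin{proof}
Call $\varphi\colon A\to\R$ \emph{Lipschitz} if, for large $n$, $d_n(x,y)\leq1$ implies $|\varphi(x)-\varphi(y)|\leq C\lambda^{-n}$. We first show that such a function is constant, by a density argument in the style of David and Semmes \cite{DS97}.

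Otherwise $\varphi(A)$ is a nondegenerate interval. Choose a Borel set $A'\subset A$ mapped bijectively onto it, and let $\rho$ be the pullback of Lebesgue measure to $A'$. By (\ref{reg}) we have $\rho\leq C\mu$. So $\mu(X)>0$, and (F) fails. The balls $B_n$ are those of a quasi-metric, for which $\mu$ is doubling on its support. Let $x_0\in A$ be a Lebesgue point at which $d\rho/d\mu>0$. There is $c>0$ such that, for each $k\geq0$ and all sufficiently large $n$,
\begin{equation}\label{dens}
\rho(B_{n+k}(y,1))\geq c\lambda^{-n-k}\qquad\text{for all }y\in X\cap B_n(x_0,10).
\end{equation}
Along a subsequence $f^{-n}x_0\to x_*$. By density of unstable leaves, the unit ball about $x_*$ contains infinitely many disjoint continua of $X$ of diameter at least some $2\delta>0$. Let $E$ be one of them. Transport it to the leaf of $f^{-n}x_0$, and let $E_n$ be the image of the result under $f^n$.

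Given $q$, there is $k_0=k_0(q,\delta)$ such that $E_n$ contains the centers of $q$ disjoint balls $B_{n+k_0}(\cdot,1)$. Their intersections with $A'$ have disjoint images under $\varphi$, of measure at least $c\lambda^{-n-k_0}$ and diameter at most $C\lambda^{-n-k_0}$. For $q$ large, two of these images are $\lambda^{-n-k_0}$ apart. Now fix $k\geq k_0$ and take $n$ large. A maximal $2$--separated subset of $E_n$ for $d_{n+k}$ contains a chain with bounded steps between the two balls. By (\ref{dens}) each of its points is next to a point of $A'$, so it has at least $c\lambda^{k-k_0}$ points. Transporting back, the $2$--neighborhood of $E$ for $d_k$ has measure at least $c\lambda^{-k_0}$. Letting $k\to\infty$ gives $\mu(E)\geq c\lambda^{-k_0}$. This cannot hold for infinitely many disjoint $E$. So Lipschitz functions are constant.

Next we claim that
\begin{equation}\label{lip}
|\theta(p)|\leq C\|\theta\|\lambda^{-n}\qquad(\theta\in V)
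\end{equation}
whenever $p$ joins two points of one continuum of $X$ and consists of at most three arcs, each $n'$--short for some $n'\geq n\geq0$. We induct on the least $r$ with $(\Phi-1)^r\theta=0$. The potential $\theta'=\Phi^{-n}\theta-\theta$ has smaller $r$, and $b(\theta')=0$. On a stable leaf it is the differential of a function. By induction this function is Lipschitz, hence constant, on each continuum of $X$. So (\ref{scale}) gives $\theta(p)=\lambda^{-n}\theta(f^{-n}p)$, which proves (\ref{lip}).

Fix $x\in A$ and a large $n_0$. Let $\varphi(y)$ be the infimum of $\sum\lambda^{-n_i}$ over chains $x=x_0,\dots,x_l=y$ in $A$ with $d_{n_i}(x_{i-1},x_i)\leq1$ and $n_i\geq n_0$. This function is Lipschitz, so it vanishes. Take a chain to $y$ with small sum and join consecutive points by $n_i$--short arcs. Erasing loops, we get an arc from $x$ to $y$ that uses at most one piece of each short arc.

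Join each junction of two pieces to $A$ along the one of the two short arcs that has the larger index $n_i$. With these connections added, each piece becomes a path to which (\ref{lip}) applies, and the connections cancel in pairs. The same works for any subarc, leaving two connections at its ends. So the arc has $\osc\leq C\sum\lambda^{-n_i}+C(\tau/\lambda)^{n_0}$.
\end{proof}

The next lemma says that a strip of small mass, bounded by such arcs and traversed by $X$, must be narrow.

\begin{lemma}\label{narrow}
For each $w\in(0,1)$ there is $\eps\in(0,1)$ with the following property. Let $\Sigma$ be a Jordan domain with $\mu(\Sigma)<\eps$, and let $a,a'\subset\partial\Sigma$ be disjoint admissible arcs. Let $s$ be a crosscut from $a$ to $a'$, at distance at least $5$ from the rest of $\partial\Sigma$. Suppose that a compact set $E\subset X$ meets every path in $\overline\Sigma$ from $a$ to $a'$, and that for some $N\geq0$
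\[ d_N(E,a\cup a')\geq10,\qquad \osc_N(a)<\eps,\qquad\osc_N(a')<\eps . \]
Then some point of $s$ is within distance $w$ of both $a$ and $a'$.
\end{lemma}

\begin{proof}
Take counterexamples with $\eps_i\to0$, and put $r=w/100$. The crosscut $s_i$ has a subpath that stays at distance at least $r$ from $a_i\cup a_i'$, with one end at distance $r$ from $a_i$ and the other at distance $r$ from $a'_i$. For large $i$ its $r/2$--neighborhood misses $X$, by (\ref{reg}). So at one of its ends $x_i$, say the first, every path in $\overline\Sigma_i$ from $x_i$ to $a_i$ meets $E_i$. The ball $B_0(x_i,w)$ meets $\partial\Sigma_i$ only in $a_i$.

Pass to a subsequence with $x_i\to x$, and identify these balls by transport with parts of the leaf of $x$. This preserves $X$, $\mu$ and $\theta_0$, so that \emph{inside the ball these do not depend on $i$}. We measure distances and draw geodesics in the leaf of $x$.

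The arc $a_i$ has a subarc running from distance $r$ to distance $3r$ from $x_i$, within the ball of radius $3r$. We can assume that its endpoints converge. Choose $o\in B_0(x,r/4)$ off the geodesic through the two limits. After passing to a subsequence, all rays from $o$ in a fixed interval of directions hit $a_i$ within distance $4r$. Each meets $E_i$ first. Three such rays, stopped at $a_i$, cut $\Sigma_i$ into three domains, two of which are bounded only by rays and $a_i$. So we can assume that there is a fixed interval $J$ of directions whose extreme rays bound, together with a subarc of $a_i$, a domain $\Pi_i\subset\Sigma_i$ containing the stopped rays with interior directions. Fix a compact interval $J'$ in the interior of $J$, and a large $n_0$. Increasing $N_i$, we can assume that $N_i\geq n_0$.

For $t\in J'$ and $n\geq n_0$, let $v_n(t)$ be the first point of the ray $t$ at $d_n$--distance $10$ from $X$. Let $Q_n(t)$ be the open $d_n$--ball of radius $10$ about a nearest point of $X$. This ball misses the segment $[o,v_n(t)]$ and subtends at $o$ an angle less than $C_0\nu^n$, for a constant $C_0$. Call $t$ \emph{$(i,n)$--good} if $Q_n(t)$ meets $a_i$. In that case the segment extends, by an $n$--short arc in $Q_n(t)$, to an arc ending at its first point on $a_i$.

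We only use directions whose rays are $\mu$--null, which excludes countably many. Let $t,t'$ be good, with $t'-t>2C_0\nu^n$. The two extended segments cut off a Jordan domain $\Delta\subset\Pi_i$. Let $\gamma$ be the path from $v_n(t)$ to $v_n(t')$ through $o$. If $\osc_n(a_i)\leq1$, Lemma \ref{pot} gives
\begin{equation}\label{stokes}
\bigl|\,\lambda^n\mu(\Delta)-|\theta_0(f^{-n}\gamma)|\,\bigr|\leq C_1 .
\end{equation}
We use this twice. First fix $n,t,t'$ and let $i\to\infty$. As $\mu(\Pi_i)\to0$, the balls $Q_n(t),Q_n(t')$ eventually do not lie in $\Pi_i$, so $t,t'$ are good. Since $\gamma$ does not depend on $i$, we get $|\theta_0(f^{-n}\gamma)|\leq C_1$. Feeding this back into (\ref{stokes}), we obtain
\begin{equation}\label{small}
\mu(\Delta)\leq2C_1\lambda^{-n}
\end{equation}
for \emph{every} $i$, $n\geq n_0$ and good pair as above with $\osc_n(a_i)\leq1$.

Given such a pair, consider directions between $t$ and $t'$, spaced about $3C_0\nu^n$ from these and from each other. Their balls $Q_{n+1}$ are disjoint, and each lies in $\Delta$ unless its direction is $(i,n+1)$--good. By (\ref{reg}) and (\ref{small}) only boundedly many lie in $\Delta$. So, as long as $t'-t$ is large compared to $\nu^n$, there is an $(i,n+1)$--good pair within $C_2\nu^n$ of $t,t'$. Here $C_2$ does not depend on $i$, $n$ or $n_0$.

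Take $n_0$ so large that $C_2\sum_{n\geq n_0}\nu^n$ is much smaller than the length of $J'$, and fix an integer $l$. For large $i$ there is an $(i,n_0)$--good pair near the ends of $J'$, and $\osc_{N_i+l}(a_i)\leq1$. We iterate up to $n=N_i+l$ and obtain a domain $\Delta$ with $\mu(\Delta)\leq2C_1\lambda^{-N_i-l}$ that contains the middle ray. That ray meets $E_i$, and the unit $d_{N_i}$--ball about the meeting point lies in $\Delta$. So $\mu(\Delta)\geq c\lambda^{-N_i}$. For large $l$ this is a contradiction.
\end{proof}

\begin{lemma}\label{finite}
Property \textup{(F)} holds.
\end{lemma}

\begin{proof}
Suppose not. In suitable coordinates on a leaf, infinitely many disjoint continua $E_i\subset X$ in a bounded part of the strip $[0,1]\times\R$ join its two sides. They are linearly ordered in the strip, and we can assume that the sequence is monotone. Take $\eps$ from Lemma \ref{narrow} for $w=1/(3D)$.

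Choose $N=N(i)$ with $d_N(E_i,E_{i-1}\cup E_{i+1})\geq11$. By Lemma \ref{thin} there are crosscuts $a,a'$ of the strip, close to $E_{i-1}$ and $E_{i+1}$, with $\osc_N<\eps$ and $d_N(E_i,a\cup a')\geq10$. Let $S$ be the domain between them. An \emph{$n$--neck} is an $n$--short crosscut of $S$ from $a$ to $a'$ of $d_n$--length at most $1$. Necks meet $E_i$, so $n$--necks exist only for $n<N$. By Lemma \ref{pot}, the part $S'$ of $S$ between two disjoint $n$--necks has
\[ \lambda^n\mu(S')\leq C_3 . \]

Fix an integer $q>2C_3/\eps$, and then $L$ with $\nu^{-1}(L-20q-10)\geq L$. Suppose that two $n$--necks are at $d_n$--distance at least $L$ from each other and from the sides of the strip. For $j=1,\dots,q$ there is a crosscut of $S'$ from $a$ to $a'$ along which the $d_n$--distance to the first neck is within $1$ of $10j$. These crosscuts divide $S'$ into $q+1$ pieces. For one of them, the two adjacent pieces form a domain of measure less than $\eps\lambda^{-n}$. We apply Lemma \ref{narrow} to its image under $f^{-n}$, and find an $(n+1)$--neck within $d_n$--distance $10q+3$ of the first neck. We do the same at the second neck. The new necks are at $d_{n+1}$--distance at least $L$.

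The domains $S$ for $i=4,8,12,\dots$ are disjoint. So for any $n$, a suitable one has $n$--necks near the lines $\{1/3\}\times\R$ and $\{2/3\}\times\R$. Start with $n$ large. The necks then drift by only $O(\nu^n)$ in total, so the construction can be repeated forever. This contradicts the bound $n<N$.
\end{proof}

\subsection*{The slices are lines}

\begin{lemma}\label{lines}
Each slice $X$ is a locally finite disjoint union of properly embedded lines.
\end{lemma}

\begin{proof}
We first show that \emph{no nondegenerate component of $X$ is bounded}. The descendants of such a component are again components. Take $R$--rigid ones with $R\to\infty$ and transport a subsequence to a limit leaf. By (F) infinitely many coincide, so there is a rigid nondegenerate component $A$. A subsequence of the components $f^{-k}A$, $k\geq0$, can be slid to one leaf, where they contain continua of definite diameter in a fixed ball. By (F) two of them meet, and hence coincide. So $f^{-l}A$ is a slide of $A$ for some $l>0$. The same then holds for all $f^{-jl}A$, contradicting rigidity.

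Next, \emph{all components are unbounded}. Lemma \ref{rescale}, applied to a segment meeting $\Lambda$, gives a nondegenerate continuum in $X$. So the closed set of points of $\Lambda$ with unbounded component is nonempty. By the previous step it is open in each unstable leaf, so it is all of $\Lambda$.

By (F), a small ball therefore meets only finitely many components of the intersection of $X$ with the closed ball of twice the radius. Hence $X$ is locally connected, and so locally arcwise connected. Also $X$ has empty interior. Otherwise, by density of unstable leaves, every point of $\Lambda$ would be interior to its slice, and $\Lambda$ would be open in $M$.

\emph{There is no Jordan curve in $X$.} Otherwise the complement of $X$ has a bounded component. The descendants of its closure are closures of bounded complementary components. The continuum $X\cup\{\infty\}\subset S^2$ is locally connected, as a continuum cannot fail to be so at just one point. Hence only finitely many of its complementary components exceed a given diameter \cite[Chapter VI]{Wh42}. Transporting as before, we find one with rigid closure. By Lemma \ref{rescale}(2) it lies in $\Lambda$, which is absurd.

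So two points $p,q$ of a component are joined by a unique arc $[p,q]$. If $p_i\to p$ and $q_i\to q$, then $[p_i,q_i]$ converges to $[p,q]$ and eventually contains any given compact subarc of its interior. A \emph{branch} at $x$ is the closure of a component of $X_0\setminus\{x\}$, where $X_0$ is the component of $x$. Call an arc of $X$ \emph{extendable} if it lies in an injective image of $\R$ in $X$ with both halves unbounded. A bounded branch contains no extendable arc.

\emph{There is no bounded branch.} Otherwise take $R$--rigid descendants, which are bounded branches, and transport a convergent subsequence to a limit leaf. For large $R$ they all contain a fixed arc $\alpha$. Let $y$ be an interior point of $\alpha$, and let $f^{-k}y\to y_*$ along a subsequence. Transport to the leaf of $y_*$ the subarcs of $f^{-k}\alpha$ that go from $f^{-k}y$ out to distance $r$ in both directions. A diagonal argument over $r\to\infty$ shows that, for some $k$, one of them contains an extendable arc. So sliding $\alpha$ along a certain unstable path produces an extendable subarc. For large $R$ the whole branch can be slid along this path and remains a bounded branch. This is a contradiction.

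Finally, suppose that some point has at least three branches. Then such points are dense in every slice. Choose one, $x_1$, in a small ball, and two branches $Y_1,Y_1'$ at it. Inductively choose such a point $x_{j+1}\in Y_j'\setminus\{x_j\}$ in the same ball, and two branches $Y_{j+1},Y'_{j+1}$ at it that avoid $x_j$. The $Y_j$ are disjoint and unbounded, contradicting (F). So the components of $X$ are intervals. They have no endpoints, as an endpoint would give a bounded branch. They are closed in the leaf and open in $X$, and the lemma follows.
\end{proof}

\subsection*{Excluding lines}
Each line of $X$ divides its leaf into two sides. The pairs (point of $\Lambda$, side of its line) form a double cover $\hat\Lambda$ of $\Lambda$, with involution $\iota$. Both $f$ and the unstable leaves lift to $\hat\Lambda$. By compactness there is $\eps_0\in(0,1/10)$ such that two points of $X$ within distance $10\eps_0$ are joined in $X$ by an arc of diameter at most $1$. So an arc that stays within $\eps_0$ of $X$ and misses $X$ runs along one side of one line.

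\begin{proof}[Proof of Theorem \ref{taut}]
\emph{Suppose first that $\mu(X)>0$.} Let $O\subset\hat\Lambda$ consist of the pairs $(x,s)$ such that $x$ is interior to an arc of $X$ which is a limit of admissible arcs on the side $s$ with $\osc\to0$. This property passes to subarcs. By (\ref{growth}) and Lemma \ref{pot}(3), $O$ is open, invariant and a union of unstable leaves.

We have $O\cap\iota O=\emptyset$. Otherwise we join approximating arcs on the two sides by two $n$--short arcs, with $n\to\infty$. This gives Jordan curves with $\theta_0\to0$ around a fixed arc of positive measure, contradicting Lemma \ref{pot}(1).

Now take a short arc that starts on a line, leaves it on a prescribed side, and does not meet $X$ again. No descendant is rigid, by Lemma \ref{rescale}(2). So the index of its first $R$--rigid descendant tends to infinity with $R$, and by (\ref{growth}) the $\osc$ of this descendant tends to $0$. A subsequence converges to an arc of $X$ from one side. The interior of that arc, with that side, lies in $O$.

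Thus $O\neq\emptyset$, and $O$ projects onto $\Lambda$ by density of unstable leaves. So $\hat\Lambda=O\sqcup\iota O$, and $\iota O$ is open, closed, invariant and a union of unstable leaves. Repeating the construction from a side in $\iota O$, we get a point of $O\cap\iota O$. This is a contradiction.

\smallskip
\emph{Suppose now that $\mu(X)=0$.} Let $P\subset\hat\Lambda$ consist of the pairs $(x,s)$ such that each ball about $x$ meets the side $s$ in positive measure. It is closed, invariant and a union of unstable leaves, and $P\cup\iota P=\hat\Lambda$ by (\ref{reg}). The set $P\cap\iota P$ is empty or everything, so $P$ is also open. By compactness, for $(x,s)\in P$ the part of $B_n(x,\eps_0/3)$ on the side $s$ has measure at least $c\lambda^{-n}$. A \emph{$P$--arc} is an admissible arc that misses $X$, stays within $\eps_0$ of it, and runs along a side in $P$.

Let $p$ be a $P$--arc and $n\geq0$. Suppose that $u,u'\in p$ are within $d_n$--distance $\eps_0$ of $X$, and that $d_n(u,u')\geq10$. Join $u$ and $u'$ to the line by $n$--short arcs of length at most $2\eps_0$. Parts of these two arcs and of $p$ bound, together with an arc $I$ of the line, a Jordan domain $\Delta$. Replace $I$ by an arc given by Lemma \ref{thin}, and erase loops near its ends. The resulting Jordan curve can be made to enclose any given compact subset of $\Delta$. Hence
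\begin{equation}\label{shadow}
\lambda^n\mu(\Delta)\leq C+\osc_n(p).
\end{equation}
On the other hand, let $y\in I$ be at $d_n$--distance at least $2$ from the ends of $I$, and let $n'\geq n$. If $B_{n'}(y,\eps_0)$ misses $p$, then $\Delta$ contains the part of $B_{n'}(y,\eps_0/3)$ on the side of $p$. We draw two consequences.

\smallskip
(a) \emph{There is $L$ such that every $P$--arc $p$ with $\diam p\geq L$ and $\osc_N(p)\leq1$, where $N\geq0$, satisfies $d_N(p,X)\leq\eps_0$.}

Indeed, suppose that $n<N$ and that $u,u'$ are as above, with $d_n(u,u')\geq L$. By (\ref{shadow}), only boundedly many disjoint balls $B_{n+1}(y,\eps_0)$ can miss $p$. So within bounded $d_n$--distance of $u$ and of $u'$ there are points of $p$ within $d_{n+1}$--distance $\eps_0$ of $X$. If $L$ is large they are at $d_{n+1}$--distance at least $L$, and (a) follows by induction.

\smallskip
(b) \emph{For each $m\geq0$ there is $k\geq0$ with $\kappa^k\leq C\max(1,(\lambda/\kappa)^m)$ such that every $P$--arc $p$ with $\osc(p)\leq1$ and $d_m(p,X)\geq\eps_0$ has $\diam f^kp<10$.}

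Here we use the Ruelle--Sullivan measures on the stable and unstable slices of $\Lambda$ \cite{RS75}. They are scaled by $\kappa^{\mp1}$ under $f$, and the mass of balls of a fixed radius centered in $\Lambda$ is bounded above and below. If $\diam f^kp\geq10$, take $n=0$ and $u,u'\in p$ with $d(f^ku,f^ku')\geq10$. Away from its ends, $I$ then contains at least $c\kappa^{k+m}$ points that are $2$--separated for $d_m$. So (\ref{shadow}) gives $\kappa^{k+m}\lambda^{-m}\leq C$. The least $k\geq 0$ violating this inequality satisfies (b).

\smallskip
We now claim that \emph{for every $\eps\in(0,1)$ and every large $j$ there is a $P$--arc $q$ with $\osc(q)<\eps$ and $d_j(q,X)=\eps_0$ that has a point at distance $\eps_0$ from $X$.}

Choose $z\notin X$ on a side in $P$, so close to $X$ that it is joined to $X$ by a very small arc with $\osc<\eps/2$. The unstable leaf of $z$ meets a basic set other than $\Lambda$. So it contains a path $\gamma$ from $z$ along which the distance to $X$ is less than $\eps_0$ until the end, where it equals $\eps_0$. Piece by piece, $f^k\gamma$ is exponentially close to an unstable leaf of $\Lambda$. By the unstable measure just recalled, its ends are joined by a chain of at most $C_\gamma\kappa^k$ of its points, with steps of unstable length at most $\delta_1$.

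Take $m\geq j$ large and $k$ as in (b). Stop the initial arc at its first point at $d_m$--distance $\eps_0$ from $X$, and call the result $p$. We move the initial point of $f^kp$ along the chain, one move at a time. After each move we restore the condition $d_m(p,X)=\eps_0$ as follows. We join the end of $p$ to $X$ by an $m$--short arc, follow $p$ until it first meets that arc, continue along that arc, and stop at the first point at $d_m$--distance $\eps_0$ from $X$. The move does not change $\osc(p)$, and the repair increases it by at most $C(\tau/\lambda)^m$. The total increase is at most
\[ CC_\gamma\max\bigl((\tau/\lambda)^m,(\tau/\kappa)^m\bigr), \]
which is less than $\eps/2$ for large $m$. As long as $p$ stays within $\eps_0$ of $X$, it is a $P$--arc, and (b) allows the next move. At the latest at the end of the chain, $p$ reaches distance $\eps_0$ from $X$. A subarc then proves the claim.

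For large $j$ and small $\eps$, the diameter of $q$ is at least $\eps_0/2$, and by (a) it is less than $L$. Fix $R$. By Lemma \ref{rescale}(1), the first $R$--rigid descendant $q_R$ of $q$ is reached by a number of moves and iterates bounded in terms of $R$ alone. So there is $l=l(R)$ such that
\[ d_{j-l}(q_R,X)\leq\eps_0<d_{j+l}(q_R,X). \]
Choose $j\geq l+R$, and then $\eps$ so small that $\osc_{j+l}(q_R)\leq1$. As $R\to\infty$, every limit of the $q_R$ meets $\Lambda$, and so lies in $\Lambda$ by Lemma \ref{rescale}(2). Fix $n$ with $\nu^{-n}\geq L$. For large $R$, the arc $f^{-n}q_R$ is a $P$--arc of diameter at least $L$. It violates (a) with $N=j+l-n$. This final contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By structural stability we can assume that $f$ is smooth. If one of the bundles has rank one, then $f$ is conjugate to a hyperbolic toral automorphism by \cite{Fr70,Ne70}. Otherwise we pass to a finite cover on which both are oriented. Theorem \ref{taut}, applied to a lift of a power of $f$ and to its inverse, shows that both are taut. So Theorem \ref{symp} applies.

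Passing to a further cover, we can assume that the resulting torus corresponds to a characteristic subgroup of $\pi_1(M)$. Then $f$ has a lift $\tilde f$. In suitable topological coordinates on the torus, some power of $\tilde f$ is a hyperbolic automorphism $A$ that commutes with the deck group $G$. A homeomorphism commuting with $A$ is affine: the bounded part $u$ of its lift satisfies $u\circ A=Au+\mathrm{const}$, and so is constant. Hence $\tilde f$ and the elements of $G$ are affine. Thus $f$ is conjugate to a hyperbolic affine automorphism of the flat manifold $T^4/G$.
\end{proof}

We close with an observation and a conjecture. The two halves of the proof use low dimensions in different ways. Theorem \ref{symp} needs $\dim M=4$, through the bound on virtual Betti numbers, and it determines $M$ only up to homeomorphism. Theorem \ref{taut} needs only that the stable leaves are planes, and Lemma \ref{rescale} needs no restriction at all. In particular, in any dimension, the stable slices of an attractor of an Anosov diffeomorphism cannot all be totally disconnected. This leads us to conjecture that the invariant bundles of every Anosov diffeomorphism are taut whenever they are orientable.

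\begin{thebibliography}{GRH14}
\bibitem[Ba08]{Ba08} S. Bauer, \emph{Almost complex $4$--manifolds with vanishing first Chern class}, J. Differential Geom. 79 (2008).
\bibitem[Bo75]{Bo75} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer (1975).
\bibitem[BM81]{BM81} M. Brin, A. Manning, \emph{Anosov diffeomorphisms with pinched spectrum}, in Lecture Notes in Math. 898, Springer (1981).
\bibitem[Br78]{Br78} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).
\bibitem[DS97]{DS97} G. David, S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press (1997).
\bibitem[Fr70]{Fr70} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).
\bibitem[FV11]{FV11} S. Friedl, S. Vidussi, \emph{Symplectic $4$--manifolds with $K=0$ and the Lubotzky alternative}, Math. Res. Lett. 18 (2011).
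\bibitem[Gh95]{Gh95} \'E. Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. 119 (1995).
\bibitem[GL16]{GL16} A. Gogolev, J.-F. Lafont, \emph{Aspherical products which do not support Anosov diffeomorphisms}, arXiv:1511.00261.
\bibitem[GRH14]{GRH14} A. Gogolev, F. Rodriguez Hertz, \emph{Manifolds with higher homotopy which do not support Anosov diffeomorphisms}, arXiv:1212.4514.
\bibitem[Hi71]{Hi71} M. Hirsch, \emph{Anosov maps, polycyclic groups and homology}, Topology 10 (1971).
\bibitem[Li06]{Li06} T.-J. Li, \emph{Quaternionic bundles and Betti numbers of symplectic $4$--manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006).
\bibitem[Li15]{Li15} T.-J. Li, \emph{Kodaira dimension in low dimensional topology}, arXiv:1511.04831.
\bibitem[Ma74]{Ma74} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974).
\bibitem[Mi95]{Mi95} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).
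\bibitem[Ne21]{Ne21} C. Neofytidis, \emph{Anosov diffeomorphisms on Thurston geometric $4$--manifolds}, arXiv:1912.01583.
\bibitem[Ne70]{Ne70} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970).
\bibitem[vdP88]{vdP88} A. van der Poorten, \emph{Solution de la conjecture de Pisot sur le quotient de Hadamard de deux fractions rationnelles}, C. R. Acad. Sci. Paris S\'er. I 306 (1988).
\bibitem[RS00]{RS00} D. Ruberman, S. Strle, \emph{Mod $2$ Seiberg--Witten invariants of homology tori}, Math. Res. Lett. 7 (2000).
\bibitem[RS75]{RS75} D. Ruelle, D. Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology 14 (1975).
\bibitem[Sm67]{Sm67} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967).
\bibitem[Su76]{Su76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
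\bibitem[Ta95]{Ta95} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).
\bibitem[Wh42]{Wh42} G. T. Whyburn, \emph{Analytic topology}, Amer. Math. Soc. Colloq. Publ. 28 (1942).
\bibitem[Zh26]{Zh26} J. Zhang, \emph{Codimension-one holomorphic Anosov diffeomorphisms}, arXiv:2609.37695.
\end{thebibliography}

\end{document}
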